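\documentclass[11pt,a4paper,twoside]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\dimss}{\dim_{\mathrm{ss}}}
\newcommand{\gd}{\operatorname{gd}}
\newcommand{\fr}{\operatorname{fr}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Dev}{\mathcal{U}}

\theoremstyle{plain}
\newtheorem{theorem}{\bfseries Theorem}
\newtheorem{lemma}[theorem]{\bfseries Lemma}
\newtheorem{sublem}[theorem]{\bfseries Sub-Lemma}
\newtheorem{proposition}[theorem]{\bfseries Proposition}
\newtheorem{corollary}[theorem]{\bfseries Corollary}
\newtheorem{df}[theorem]{\bfseries Definition}
\theoremstyle{remark}
\newtheorem{observation}[theorem]{\bfseries Observation}
\newtheorem{rem}[theorem]{\bfseries Remark}
\newtheorem{notation}[theorem]{\bfseries Notation}

\begin{document}

\title[The CAT(0) dimension of two-dimensional hyperbolic groups]{The CAT(0) dimension \\ of two-dimensional hyperbolic groups}
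\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{CAT(0) dimension} of a group is the least dimension of a complete CAT(0) space on which it acts properly by semisimple isometries.
We show that it takes arbitrarily large finite values on torsion-free hyperbolic groups of geometric dimension two.
On hyperbolic right-angled Coxeter groups with a two-dimensional classifying space for proper actions, it takes every value $n \geq 2$.
The lower bounds come from the intersection pattern of the fixed point sets of torsion elements, and from its analogue for almost fixed points.

We further realise every pair $3 \leq g \leq n$ as the geometric dimension and the CAT(0) dimension of a torsion-free group.
All our groups act properly and cocompactly on CAT(0) cube complexes.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a discrete group. Write $\gd \Gamma$ for its \emph{geometric dimension}, the least dimension of a classifying space $\underline{E}\Gamma$ for proper actions. If $\Gamma$ is torsion-free, this is the least dimension of an aspherical complex with fundamental group $\Gamma$.
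Write $\dimss \Gamma$ for its \emph{CAT(0) dimension}, the least dimension of a complete CAT(0) space on which $\Gamma$ acts properly by semisimple isometries; it is infinite if there is no such space of finite dimension.
Non-positive curvature is one of the main sources of classifying spaces, and the difference between the two numbers measures what it costs to insist on it.
Background can be found in the monographs \cite{BH, DavisBook}.

It is easy to make this difference infinite, as the Baumslag--Solitar group $BS(1,2)$ shows. The question of \emph{finite} gaps was taken up by Brady and Crisp \cite{BC02} and by Bridson \cite{Bridson}, who found groups of geometric dimension 2 and CAT(0) dimension 3.
More examples with these two values are due to Crisp \cite{Crisp}, and parabolic isometries were admitted in \cite{FSY}.
Brady and Crisp \cite{BC07} then constructed two-dimensional hyperbolic groups with no proper action on a proper CAT(0) space of dimension 2.
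All these results exclude only spaces of dimension at most two. To our knowledge, the literature contains no two-dimensional group whose CAT(0) dimension has been shown to be finite and greater than three.

For actions on cube complexes, arbitrarily large gaps were obtained by Jankiewicz \cite{Jankiewicz} and by Kropholler and O'Donnell \cite{KO}. Cubical bounds do not pass to general CAT(0) spaces: the groups of \cite{Jankiewicz} can be chosen to have CAT(0) dimension~2.
In another direction, the recent preprint \cite{OpenAI} gives a two-dimensional hyperbolic group which acts geometrically on no proper CAT(0) space at all.
Here we consider groups which do have such an action, and we show that the finite gap is unbounded already in the lowest geometric dimension in which a gap can occur.
We call a group \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex.

\begin{theorem} \label{main}
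For every $n \geq 1$, there is a torsion-free cubulated hyperbolic group $G$ which is the fundamental group of a finite aspherical $2$-complex and satisfies
$$ n < \dimss G < \infty .$$
\end{theorem}

If we allow torsion, or one more dimension, we can prescribe the exact value.

\begin{theorem} \label{Coxeter}
For every $n \geq 2$, there is a hyperbolic right-angled Coxeter group $W$ with a cocompact $2$-dimensional model for $\underline{E}W$ and with $\dimss W = n$.
\end{theorem}

\begin{theorem} \label{pairs}
For all integers $3 \leq g \leq n$, there is a torsion-free cubulated group $G$ with $\gd G = g$ and $\dimss G = n$.
\end{theorem}

Our treatment of groups with torsion resembles the \emph{torsion subcomplex reduction} which Rahm \cite{Rahm} introduced to compute the homology of the Bianchi groups.
He retains only the cells fixed by torsion elements, shows that the finite subgroups dictate how these cells meet, and then passes to a smaller complex carrying the same homological information.
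Our concern here is dimension.
For a right-angled Coxeter group, the fixed point sets of the generators meet according to one and the same simplicial complex $L$ in every proper action on a complete CAT(0) space.
If all full subcomplexes of $L$ have the homotopy type of graphs, then the torsion subcomplex, and with it the whole classifying space, can be reduced to dimension two (lemma~\ref{reduction}).
In a CAT(0) space of dimension $n$, however, convexity forces a reduction of a special kind: some simplex of $L$ with at most $n$ vertices lies in only one maximal simplex (lemma~\ref{freeSimplex}).
Theorems \ref{Coxeter} and \ref{pairs} come from complexes which admit the first kind of reduction and not the second.

In theorem \ref{main} there is no torsion, so we replace fixed points by points of small displacement.
We impose conjugacy relations which force these sets to meet like the facets of an $(n+1)$-simplex.
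In dimension $n$ they must then have a common point, and this makes the displacement of a certain finite set at most a proper fraction of itself.

Helly's theorem has been applied to fixed point sets by Farb \cite{Farb} and, for Coxeter groups, by Barnhill \cite{Barnhill}. The singular sets of Coxeter groups were used to bound dimensions by Brady, Leary and Nucinkis \cite{BLN}. We also use Wegner's sweeping argument \cite{Wegner}, Bestvina's construction of small chambers \cite{Bestvina}, and an inequality of Breuillard and Fujiwara \cite{BreuillardFujiwara}.

\subsection{Organisation of the paper}
Section \ref{action} collects the constraints which a bound on the dimension puts on sets of small displacement.
In section \ref{reductionSection}, we reduce the torsion subcomplexes of graph products of finite cyclic groups.
Section \ref{flag} provides the flag complexes to which this is applied.
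We prove theorems \ref{Coxeter} and \ref{pairs} in section~\ref{exact}, and theorem \ref{main} in section~\ref{torsionFree}, which depends only on section~\ref{action}.
An appendix recalls the proof of the inequality of Breuillard and Fujiwara.

\section{The action on a CAT(0) space} \label{action}

Throughout, $X$ is a non-empty complete CAT(0) space with metric $d$, and actions are by isometries. We do not assume that $X$ is locally compact.
Following Kleiner \cite{Kleiner}, we define $\dim X$ as the supremum of the covering dimensions of the compact subsets of $X$. (Lytchak \cite{Lytchak} has shown that this is the covering dimension of $X$.)
An action is \emph{proper} if every point has a neighbourhood which meets its translate by $g$ for only finitely many group elements $g$. An isometry $g$ is \emph{semisimple} if $x \mapsto d(x,gx)$ attains its infimum.
Proper cocompact actions are by semisimple isometries \cite[II.6.10]{BH}, so cubulated groups have finite CAT(0) dimension.

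We use the following form of Helly's theorem.

\begin{theorem}[Kleiner \cite{Kleiner}, Ivanov {\cite[theorem 1.1]{Ivanov}}] \label{Helly}
Let $\dim X \leq n$, and consider a finite family of closed convex subsets of $X$. If every subfamily with at most $n+1$ members has a common point, then so has the whole family.
\end{theorem}

\subsection{Sets of small displacement}
Let a group $\Gamma$ act on $X$.

\begin{df}
For a finite subset $E \subset \Gamma$ and $r \geq 0$, put
$$ C_r(E) := \{ x \in X \mid d(x,gx) \leq r \text{ for all } g \in E \}. $$
The \emph{joint displacement} of $E$ is $\lambda(E) := \inf \{ r \mid C_r(E) \neq \emptyset \}$.
\end{df}

The sets $C_r(E)$ are closed and convex \cite[II.6.2]{BH}, and $C_0(E)$ is the fixed point set of~$E$.

\begin{observation} \label{words}
The number $\lambda(E)$ is finite and invariant under conjugation of $E$. If every element of $E'$ is a product of at most $k$ elements of $E \cup E^{-1}$, then the triangle inequality gives $\lambda(E') \leq k \lambda(E)$.
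\end{observation}

\begin{corollary} \label{HellyDisplacement}
Let $\dim X \leq n$, and let $E_1, \ldots, E_m$ be finite subsets of $\Gamma$. Then
$$ \lambda(E_1 \cup \ldots \cup E_m) = \max_{|I| \leq n+1} \lambda \Bigl( \bigcup_{i \in I} E_i \Bigr). $$
\end{corollary}
\begin{proof}
The inequality $\geq$ is clear. For any $r$ greater than the right hand side, apply theorem \ref{Helly} to the sets $C_r(E_i)$.
\end{proof}

For a finite subset $A$ of a group, let $B_N(A)$ be the set of products of at most $N$ elements of $A \cup A^{-1}$. The next lemma is proved in the appendix.

\begin{lemma}[Breuillard/Fujiwara \cite{BreuillardFujiwara}] \label{growth}
For every finite subset $A \subset \Gamma$ and every $N \geq 1$,
$$ \lambda(A) \leq \frac{2}{\sqrt{N}} \, \lambda(B_N(A)). $$
\end{lemma}

\subsection{Free simplices in nerves}
Our simplicial complexes are finite and contain the empty simplex. We identify a simplex with its set of vertices, and call the maximal simplices \emph{facets}.

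\begin{df}
A simplex of $L$ is \emph{free} if it is contained in exactly one facet, possibly itself. We write $\fr(L)$ for the least number of vertices of a free simplex of $L$.
\end{df}

The following lemma adapts the argument given by Wegner \cite{Wegner} for Euclidean space.

\begin{lemma} \label{freeSimplex}
Let $L$ be the nerve of a finite family $(C_v)$ of non-empty closed convex subsets of $X$. Then $\dim X \geq \fr(L)$.
\end{lemma}
\begin{proof}
Let $n = \dim X$ be finite, and fix $o \in X$. For a simplex $\tau$ of $L$, let $x_\tau$ be the unique point of $\bigcap_{v \in \tau} C_v$ nearest to $o$, with $x_\emptyset = o$, and put $r(\tau) := d(o,x_\tau)$.
If $\tau \subset \tau'$, then $r(\tau) \leq r(\tau')$, and equality implies $x_\tau = x_{\tau'}$. In particular, the maximum of $r$ is attained at some facet $\sigma$.

If $r(\sigma) = 0$, then all $C_v$ contain $o$, so $L$ is a simplex and $\fr(L) = 0$.
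Otherwise, let $r'$ be the greatest value of $r$ which is smaller than $r(\sigma)$.
The closed ball of radius $r'$ around $o$ and the sets $C_v$, $v \in \sigma$, have no common point.
By theorem \ref{Helly}, some subfamily with at most $n+1$ members has no common point, and this subfamily must include the ball.
So there is $\tau \subset \sigma$ with $|\tau| \leq n$ and $r(\tau) > r'$, that is, $r(\tau) = r(\sigma)$.

Let $\sigma'$ be any facet containing $\tau$. As $r(\tau)$ is maximal, we have $x_{\sigma'} = x_\tau = x_\sigma$. Hence $\sigma \cup \sigma'$ is a simplex of $L$, and $\sigma' = \sigma$. Thus $\tau$ is free.
\end{proof}

\section{Small chambers for graph products} \label{reductionSection}

Let $L$ be a flag complex, and attach a prime $p_v$ to each vertex $v$. Consider the graph product
$$ \Gamma_L := \langle\, a_v \mid a_v^{p_v} = 1, \ \ [a_u,a_v] = 1 \text{ for all edges } \{u,v\} \text{ of } L \,\rangle . $$
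If all $p_v$ equal 2, this is the right-angled Coxeter group of $L$.
For a full subcomplex $M$, killing the generators outside $M$ retracts $\Gamma_L$ onto $\Gamma_M$, so we can view $\Gamma_M$ as a subgroup.
It is finite when $M$ is a simplex, and an infinite free product when $M$ consists of two non-adjacent vertices.

\begin{lemma} \label{rigidity}
If $\Gamma_L$ acts on $X$ with finite point stabilisers, then the nerve of the fixed point sets of the generators $a_v$ is $L$. Consequently, $\dim X \geq \fr(L)$.
\end{lemma}
\begin{proof}
For a simplex $\sigma$, the finite group $\Gamma_\sigma$ has a fixed point \cite[II.2.8]{BH}. As $L$ is flag, any other set of vertices contains a non-adjacent pair. The corresponding generators generate an infinite group, so they have no common fixed point. Now apply lemma \ref{freeSimplex}.
\end{proof}

\begin{df}
A \emph{chamber} over $L$ is a finite CW-complex $B$ with a subcomplex $B_v$ for each vertex $v$, such that $B_\sigma := \bigcap_{v \in \sigma} B_v$ is contractible if $\sigma$ is a simplex of $L$, and empty otherwise. Here $B_\emptyset := B$.
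\end{df}

For $x \in B$, put $\sigma(x) := \{ v \mid x \in B_v \}$. We define $\Dev(B) := (\Gamma_L \times B)/\!\sim$, where $(g,x) \sim (g',x)$ if $g^{-1}g' \in \Gamma_{\sigma(x)}$.
This is a proper $\Gamma_L$-complex with orbit space $B$. Its torsion subcomplexes in the sense of \cite{Rahm}, for the various primes, together make up $\bigcup_v B_v$. We write $B_{>\sigma}$ for the union of the $B_\tau$ with $\tau \supsetneq \sigma$.

The \emph{standard chamber} $K$ is the order complex of the poset of all simplices of $L$, the empty one included, with $K_v$ spanned by the simplices containing $v$.
By Davis \cite{DavisBuildings} and Meier \cite{Meier}, $\Dev(K)$ is a subdivided CAT(0) cube complex. Thus $\Gamma_L$ is cubulated, $\Dev(K)$ is a model for $\underline{E}\Gamma_L$, and each finite subgroup of $\Gamma_L$ is conjugate into some $\Gamma_\sigma$.
We now replace $K$ by a smaller chamber, following Bestvina \cite{Bestvina}.

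\begin{df}
We call $L$ \emph{graph-like} if each of its full subcomplexes is homotopy equivalent to a finite graph, possibly empty or disconnected.
\end{df}

\begin{lemma} \label{reduction}
If $L$ is a graph-like flag complex, then there is a cocompact model for $\underline{E}\Gamma_L$ of dimension at most $2$.
\end{lemma}

This is the conjunction of the following two sub-lemmata.

\begin{sublem}
For any chamber $B$ over $L$, the complex $\Dev(B)$ is equivariantly homotopy equivalent to $\Dev(K)$.
\end{sublem}
\begin{proof}
We construct a map $f \colon B \to K$ with $f(B_\sigma) \subset K_\sigma$ for all $\sigma$, by descending induction on $|\sigma|$. At each step, $f$ is already defined on $B_{>\sigma}$, with values in $K_\sigma$, and it extends over $B_\sigma$ because $K_\sigma$ is contractible.
In the same way we obtain a map $f' \colon K \to B$ with $f'(K_\sigma) \subset B_\sigma$, and homotopies from $f'f$ and $ff'$ to the identity which preserve every $B_\sigma$, respectively every $K_\sigma$.
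These maps and homotopies can only enlarge $\sigma(x)$. So they induce equivariant maps and homotopies on $\Dev(B)$ and $\Dev(K)$.
\end{proof}

\begin{sublem}
A graph-like flag complex admits a chamber of dimension at most~$2$.
\end{sublem}
\begin{proof}
By descending induction on $|\sigma|$, we attach finitely many cells \emph{of type} $\sigma$, in such a way that the cells whose type contains $\sigma$ form a contractible subcomplex $B_\sigma$. The rule $B_\sigma \cap B_\tau = B_{\sigma \cup \tau}$ then holds automatically, the right hand side being empty if $\sigma \cup \tau$ is not a simplex.

For a facet $\sigma$, let $B_\sigma$ be a point.
For any other simplex $\sigma$, the complex $B_{>\sigma}$ is covered by the subcomplexes $B_{\sigma \cup \{v\}}$, where $v$ runs through the vertices of the link $\lk \sigma$. By the nerve theorem, it is homotopy equivalent to $\lk \sigma$.
Links in flag complexes are full, so $B_{>\sigma}$ has the homotopy type of a finite graph.
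Attach edges to make it connected, and then 2-cells along a free basis of the fundamental group. The resulting complex $B_\sigma$ is contractible.
\end{proof}

\section{Flag complexes without small free simplices} \label{flag}

A flag complex is \emph{square-free} if every cycle of length four in its 1-skeleton has a chord.
Lemmata \ref{rigidity} and \ref{reduction} lead us to look for complexes which are homotopically small, but in which no collapse can start at a small simplex. Such a discrepancy, by a factor of $3/2$, was found by Matou\v{s}ek and Tancer \cite{MatousekTancer}. For our groups we need the following statement about flag complexes.

\begin{lemma} \label{complexes}
For every $n \geq 1$, there is a square-free, graph-like flag complex $L$ with $\fr(L) \geq n$.
\end{lemma}

We argue by induction. Let $L$ be a square-free, graph-like flag complex with $\fr(L) \geq 1$, with vertex set $V$ and facets $\sigma_1, \ldots, \sigma_m$.
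As free groups are residually finite, there is a finite group $\Lambda$ with generators $g_1, \ldots, g_m$ which satisfy no non-trivial reduced relation of length at most 11.
Let $\Theta$ be its Cayley graph, with an edge from $c$ to $cg_i$ for all $c \in \Lambda$ and all $i$. Every ball of radius 5 in $\Theta$ spans a tree.

\begin{notation}
For the edge $e$ from $c$ to $cg_i$, put $\sigma_e := \sigma_i \times \{c\} \subset V \times \Lambda$.
For $c \in \Lambda$, let $\kappa_c$ be the simplex on the union of the sets $\sigma_e$ over the edges $e$ ending at $c$. That is,
$$ \kappa_c := \bigcup_{i=1}^m \sigma_i \times \{c g_i^{-1}\}. $$
The \emph{block} at $c$ is the join $M_c := \kappa_c * (L \times \{c\})$. We define the simplicial complex $L' := \bigcup_{c \in \Lambda} M_c$ on the vertex set $V \times \Lambda$.
\end{notation}

Each block is flag and square-free, being the join of $L$ with a simplex. The set $\sigma_e$ is a simplex of the blocks at both ends of $e$.

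For a vertex $x = (v,c)$ of $L'$, let $\Theta_x \subset \Theta$ be the union of the closed edges $e$ with $x \in \sigma_e$. This is a star with centre $c$, and it contains a vertex $c'$ exactly when $x \in M_{c'}$.
So adjacent vertices of $L'$ have intersecting stars.
Hence the stars of all vertices at distance at most two from $x$ lie in the ball of radius 5 around $c$, where we can treat them as subtrees of a tree.
In particular, for each non-empty simplex $\tau$ of $L'$,
$$ \Theta_\tau := \bigcap_{x \in \tau} \Theta_x $$
is a non-empty tree.

\begin{sublem} \label{full}
If the vertices of a simplex $\tau$ of $L'$ all lie in $M_c$, and also all lie in a second block, then $\tau \subset \sigma_e$ for some edge $e$ at $c$. In particular, each block is a full subcomplex of $L'$.
\end{sublem}
\begin{proof}
We may assume that $\tau$ is non-empty. The tree $\Theta_\tau$ contains $c$ and a second vertex, so it contains an edge $e$ at $c$. This means that $\tau \subset \sigma_e$, and $\sigma_e$ is a simplex of $M_c$.
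\end{proof}

\begin{sublem} \label{flagness}
The complex $L'$ is flag and square-free.
\end{sublem}
\begin{proof}
The stars of a set of pairwise adjacent vertices are pairwise intersecting subtrees of a tree, so they have a common vertex $c$. The given vertices then lie in $M_c$, which is full and flag. So they span a simplex.

Now let $x_1, x_2, x_3, x_4$ be a cycle. If the four stars have a common vertex, then the cycle lies in a block and has a chord there.
Otherwise, two of the stars are disjoint. They belong to opposite vertices, say $x_1$ and $x_3$.
In the tree containing the four stars, choose an edge $e$ which separates $\Theta_{x_1}$ from $\Theta_{x_3}$. Both $\Theta_{x_2}$ and $\Theta_{x_4}$ contain $e$. So $x_2$ and $x_4$ lie in $\sigma_e$ and are adjacent.
\end{proof}

\begin{sublem} \label{graphlike}
The complex $L'$ is graph-like.
\end{sublem}
\begin{proof}
Let $J$ be a full subcomplex of $L'$. Let $P \subset J \times \Theta$ be the union of the sets $\tau \times \Theta_\tau$, over the non-empty closed simplices $\tau$ of $J$.
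For $\tau \subset \tau'$ we have $\Theta_{\tau'} \subset \Theta_\tau$. So by moving the first coordinate linearly to the barycentre of $\tau$, we deform the pre-image in $P$ of the open star of $\tau$ onto a copy of the tree $\Theta_\tau$.
The nerve theorem, applied to the pre-images of the open stars of the vertices, now shows that $P$ is homotopy equivalent to $J$.

Next, project $P$ to $\Theta$. The fibre over a vertex $c$ is $J \cap M_c$, by sub-lemma \ref{full}. The fibre over an interior point of an edge $e$ is $J \cap \sigma_e$, which is a simplex or empty.
Hence $P$ is homotopy equivalent to the disjoint union of the complexes $J \cap M_c$ with finitely many arcs attached.
Each $J \cap M_c$ is a cone if $J$ meets $\kappa_c$, and is a full subcomplex of $L \times \{c\}$ otherwise. In both cases it has the homotopy type of a finite graph, and so has $P$.
\end{proof}

\begin{sublem} \label{increase}
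We have $\fr(L') \geq \fr(L) + 1$.
\end{sublem}
\begin{proof}
The facets of $M_c$ are the simplices $\phi(c,i) := \kappa_c \cup (\sigma_i \times \{c\})$. Each of them has vertices with different second coordinates, so it is contained in no $\sigma_e$. By sub-lemma \ref{full}, it lies in no other block. Therefore the $\phi(c,i)$ are pairwise distinct, and they are the facets of $L'$.

Let $\tau \subset \phi(c,i)$ be free in $L'$, and put $\tau_0 := \{ v \mid (v,c) \in \tau \} \subset \sigma_i$.
\begin{itemize}
\item If $\tau_0 \subset \sigma_j$, then $\tau \subset \phi(c,j)$, so $j = i$. Thus $\tau_0$ is free in $L$.
\item If $\tau$ had no vertex in $\kappa_c$, then $\tau \subset \sigma_i \times \{c\} \subset \kappa_{cg_i} \subset \phi(cg_i,1)$, and $\tau$ would not be free.
\end{itemize}
Hence $|\tau| \geq |\tau_0| + 1 \geq \fr(L)+1$.
\end{proof}

\begin{proof}[Proof of lemma {\rm \ref{complexes}}]
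For $n = 1$, take two isolated vertices. The induction step is given by sub-lemmata \ref{flagness}, \ref{graphlike} and \ref{increase}.
\end{proof}

\section{Results for graph products and their central extensions} \label{exact}

We will use two standard facts about non-empty compact metric spaces: covering dimension is subadditive under products, and taking the product with an interval raises it by exactly one.

\subsection{Prescribing the CAT(0) dimension}

\begin{lemma} \label{step}
Let $M$ be the full subcomplex obtained from a flag complex $L$ by deleting a vertex $v$. Then $\dimss \Gamma_L \leq \dimss \Gamma_M + 1$.
\end{lemma}
\begin{proof}
Let $\Gamma_M$ act properly by semisimple isometries on $X$, and let $\Gamma_L$ act on $X$ through the retraction onto $\Gamma_M$. Let $\mathcal{T}$ be the Bass--Serre tree of the splitting
$$ \Gamma_L = \Gamma_M *_{\Gamma_{\lk v}} \bigl( \Gamma_{\lk v} \times \langle a_v \rangle \bigr). $$
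The diagonal action on $X \times \mathcal{T}$ is by semisimple isometries, and $\dim (X \times \mathcal{T}) \leq \dim X + 1$.
The retraction has finite kernel on each of the two factors of the splitting. So the stabiliser of any point $t \in \mathcal{T}$ acts properly on $X$.
An element which moves $t$ by a sufficiently small distance fixes $t$. Hence the diagonal action is proper.
\end{proof}

\begin{proposition} \label{allValues}
Let $n \geq 2$. There is a square-free, graph-like flag complex $L$ with $\dimss \Gamma_L = n$ and all $p_v$ equal to $2$. There is also such a complex with $\dimss \Gamma_L = n$ and pairwise distinct primes $p_v$.
\end{proposition}
\begin{proof}
Take the complex provided by lemma \ref{complexes}, and choose primes for its vertices in the required way. By lemma \ref{rigidity}, its graph product has CAT(0) dimension at least $n$.
Exhaust the complex by full subcomplexes, adding one vertex at a time. All of them are square-free, graph-like and flag.
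The CAT(0) dimensions of their graph products start at 0, and by lemma \ref{step} they increase by at most one at each step. So one of them equals $n$.
\end{proof}

\begin{proof}[Proof of theorem {\rm \ref{Coxeter}}]
Take $W = \Gamma_L$ from proposition \ref{allValues}, with all $p_v = 2$. It is hyperbolic because $L$ is square-free, by the criterion of Gromov and Moussong \cite[chapter 12]{DavisBook}. Lemma \ref{reduction} provides the model for $\underline{E}W$. Its dimension is exactly 2, since $W$ cannot act properly on a tree.
\end{proof}

\begin{rem}
Lemma \ref{rigidity} does not assume semisimplicity, and the proof of lemma~\ref{step} works without it. So theorem \ref{Coxeter} also holds for the variant of the CAT(0) dimension in which parabolic isometries are allowed.
\end{rem}

\subsection{Central extensions}

\begin{lemma} \label{central}
Let $z$ be a central element of a group $G$, and let $h \colon G \to \R$ be a homomorphism with $h(z) = 1$. Then $\dimss G = \dimss (G/\langle z \rangle) + 1$.
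\end{lemma}
\begin{proof}
If $G/\langle z \rangle$ acts properly by semisimple isometries on $Y$, then so does $G$ on $Y \times \R$, where $g$ translates the second factor by $h(g)$.

Conversely, let $G$ act properly by semisimple isometries on $X$. The element $z$ has infinite order, so it acts as a hyperbolic isometry.
Its set of minimal displacement is closed, convex and $G$-invariant. It splits as $Y \times \R$, where $G$ respects the splitting and $z$ acts trivially on $Y$ and by a non-trivial translation on $\R$ \cite[II.6.8]{BH}.
The induced action of $G/\langle z \rangle$ on $Y$ is by semisimple isometries \cite[II.6.2, II.6.9]{BH} and is proper \cite[II.6.10]{BH}. Finally, $\dim Y + 1 \leq \dim X$.
\end{proof}

\begin{proof}[Proof of theorem {\rm \ref{pairs}}]
Take $L$ from proposition \ref{allValues}, with pairwise distinct primes and $\dimss \Gamma_L = n-g+2$. Put
$$ \widetilde{\Gamma} := \langle\, z, \ b_v \mid b_v^{p_v} = z, \ \ [b_u,b_v] = 1 \text{ for all edges } \{u,v\} \text{ of } L \,\rangle . $$
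The element $z$ is central, with quotient $\Gamma_L$, and $h(b_v) := 1/p_v$ defines a homomorphism to $\R$ with discrete image and $h(z) = 1$.
By repeated application of lemma \ref{central}, the group $G := \widetilde{\Gamma} \times \Z^{g-3}$ has CAT(0) dimension $n$.

An element of finite order in $\widetilde{\Gamma}$ is conjugate to one which maps into some $\Gamma_\sigma$, and so has the form $z^k \prod_{v \in \sigma} b_v^{k_v}$ with $0 \leq k_v < p_v$. It is killed by $h$, whence $k + \sum_v k_v/p_v = 0$. As the primes are distinct, all exponents vanish. So $G$ is torsion-free.

Let $G$ act on $\R^{g-2}$ by translations, using $h$ in the first coordinate. Then it acts properly and cocompactly on $\Dev(K) \times \R^{g-2}$, so it is cubulated. Replacing $\Dev(K)$ by the model of lemma \ref{reduction} shows that $\gd G \leq g$.

For the opposite inequality, note that $H := \ker h$ embeds in $\Gamma_L$ with finite index. The finitely generated group $\Gamma_L$ is not virtually free, because it does not act properly on a tree. By the Stallings--Swan theorem, $H$ has cohomological dimension at least 2. So the subgroup $H \times \langle z \rangle \times \Z^{g-3}$ of $G$ has cohomological dimension at least~$g$.
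\end{proof}

\section{Results for torsion-free hyperbolic groups} \label{torsionFree}

\begin{notation} \label{parameters}
Fix $n \geq 1$, and put
$$ \ell := 3n+4, \qquad N := 4(n+2)^2\ell^2 + 1. $$
Let $\beta$ be the number of elements of length at most $N$ in the free group of rank $n+1$. Choose a prime
$$ q \geq (n+1)(n+2)\,\beta\,\ell^{\,n+1}, $$
and let $S$ be an alphabet of $\ell q$ letters $s_{i,a}$, where $1 \leq i \leq \ell$ and $a \in \F_q$. We write $F(S)$ for the free group on $S$.
\end{notation}

\subsection{A malnormal subgroup with many short generators}
We need many words with small overlaps, of a length which does not grow with $N$. We take them from a Reed--Solomon code. To each of the $q^{n+2}$ polynomials $f$ over $\F_q$ of degree at most $n+1$, we associate the word
$$ u_f := s_{1,f(1)} \, s_{2,f(2)} \cdots s_{\ell,f(\ell)} . $$
As $q > \ell$, the words of two distinct polynomials agree in at most $n+1$ positions.

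\begin{lemma} \label{malnormal}
The words $u_f$ freely generate a malnormal subgroup $U$ of $F(S)$.
\end{lemma}
\begin{proof}
Write $u_f = \alpha_f \mu_f \omega_f$, with factors of lengths $n+1$, $n+2$ and $n+1$. Take the tree of prefixes of the words $\alpha_f$ and the tree of suffixes of the words $\omega_f$, and identify their roots. For each $f$, attach an arc labelled $\mu_f$ from the end of $\alpha_f$ to the beginning of $\omega_f$.
The fundamental group of the resulting labelled graph $\Xi$ is free on the loops which read the words $u_f$.
Two arcs with the same initial vertex have different first letters, for otherwise two of our words would agree in $n+2$ positions. The same holds for terminal vertices and last letters.
So $\Xi$ immerses in the rose on $S$. Therefore the $u_f$ are a basis of $U$, and the universal cover $\widetilde{\Xi}$ embeds as a $U$-invariant subtree in the Cayley tree of $F(S)$ \cite{Stallings}.

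The letters of $\mu_f$ occur only on the attached arcs, each in the position given by its first index, and $\mu_f$ determines $f$. So the only path in $\Xi$ labelled $\mu_f$ is the arc belonging to $f$.

Let $g \in F(S)$ and $1 \neq u \in U \cap gUg^{-1}$. The axis of $u$ lies in $\widetilde{\Xi} \cap g\widetilde{\Xi}$. Removing the open arcs from $\Xi$ leaves a finite tree, so this axis contains a whole lift $I \subset \widetilde{\Xi}$ of some arc.
The segment $g^{-1}I$ lies in $\widetilde{\Xi}$ and has the same label as $I$. Hence it is a lift of the same arc, and thus a $U$-translate of $I$. As $F(S)$ acts freely on its Cayley tree, we obtain $g \in U$.
\end{proof}

\subsection{The group}
For each subset $A \subset S$ with $n+1$ elements, and each of the $\beta$ elements $w \in B_N(A) \subset F(S)$, take $n+1$ new letters $y_{A,w,1}, \ldots, y_{A,w,n+1}$. Let $F$ be the free group on $S$ and all the new letters. Define $y_{A,w,0} \in F$ by the equation
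\begin{equation} \label{factorisation}
w = y_{A,w,0} \; y_{A,w,1} \cdots y_{A,w,n+1}.
\end{equation}
For $0 \leq j \leq n+1$, put
$$ Y_{A,j} := \{ y_{A,w,j} \mid w \in B_N(A) \}, \qquad T_{A,j} := \bigcup_{i \neq j} Y_{A,i}. $$

\begin{observation} \label{basis}
The disjoint union of $S$ and $T_{A,j}$ is part of a basis of $F$.
For $j = 0$ this is clear. For $j \geq 1$, replace the letter $y_{A,w,j}$ by $y_{A,w,0}$ for each $w$. This is a change of basis, because $y_{A,w,0}$ involves that letter exactly once, and involves none of the other replaced letters.
Consequently, some retraction $F \to F(S)$ kills $T_{A,j}$, and every conjugate of $\langle T_{A,j} \rangle$ in $F$ meets $F(S)$ trivially.
\end{observation}

The number of triples $(A,j,y)$ with $y \in T_{A,j}$ is
$$ \binom{\ell q}{n+1} (n+2)(n+1)\beta \ \leq \ q^{n+2}, $$
by our choice of $q$. So we can assign pairwise distinct words $u(A,j,y)$ of the form $u_f$ to these triples. With one stable letter $t_{A,j}$ for each pair $(A,j)$, we define
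\begin{equation} \label{presentation}
G := \bigl\langle\, F, \ t_{A,j} \ \bigm| \ t_{A,j} \, y \, t_{A,j}^{-1} = u(A,j,y) \text{ for all } A, j \text{ and } y \in T_{A,j} \,\bigr\rangle .
\end{equation}
Let $U_{A,j}$ be generated by the words $u(A,j,y)$ with $y \in T_{A,j}$. By lemma \ref{malnormal} and observation~\ref{basis}, each stable letter identifies a basis of $\langle T_{A,j} \rangle$ with a basis of $U_{A,j}$.
So $G$ is a multiple HNN extension of $F$.
Its presentation complex is a finite graph of graphs with $\pi_1$-injective attaching maps. Hence this 2-complex is aspherical, and $G$ is torsion-free.

\subsection{Hyperbolicity and cubulation}
We rely on the following two results.

\begin{theorem}[Bestvina/Feighn \cite{BestvinaFeighn}, Kapovich {\cite[theorem 1.2]{Kapovich}}] \label{combination}
Consider a finite graph of hyperbolic groups whose edge groups are quasiconvex in the adjacent vertex groups. Suppose that all sufficiently long geodesic segments in the Bass--Serre tree have trivial pointwise stabiliser. Then the fundamental group is hyperbolic, and the vertex groups are quasiconvex in it.
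\end{theorem}

\begin{theorem}[Wise {\cite[theorem 13.3 and lemma 7.14]{Wise}}] \label{hierarchy}
Suppose that a hyperbolic group can be built from trivial groups by finitely many amalgamated products and HNN extensions, each along a finitely generated subgroup which is quasi-isometrically embedded in the group obtained at that step. Then it is virtually compact special and cubulated.
\end{theorem}

\begin{lemma} \label{cubulated}
The group $G$ is hyperbolic and cubulated.
\end{lemma}
\begin{proof}
The subgroup $U$ is malnormal in the free factor $F(S)$, hence in $F$. The groups $U_{A,j}$ are generated by disjoint subsets of a basis of $U$. So for $g \in F$, the intersection $U_{A,j} \cap gU_{A',j'}g^{-1}$ is trivial unless $(A',j') = (A,j)$ and $g \in U_{A,j}$.
By observation \ref{basis}, the intersection $U_{A,j} \cap g \langle T_{A',j'} \rangle g^{-1}$ is always trivial.

Every edge of the Bass--Serre tree has one end at which it is attached through a group $U_{A,j}$. We have just seen that its stabiliser intersects trivially the stabiliser of every other edge at that end.
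Applying this to the middle edge, we find that each geodesic segment with three edges has trivial pointwise stabiliser.
Finitely generated subgroups of $F$ are quasiconvex in $F$. So by theorem \ref{combination}, $G$ is hyperbolic, and $F$ and the edge groups are quasiconvex in $G$.

The same argument applies when only some of the stable letters are present. Adjoining them to $F$ one at a time therefore gives a hierarchy as required in theorem~\ref{hierarchy}.
\end{proof}

\subsection{The actions in low dimension}

\begin{proposition} \label{zero}
For every action of $G$ on a complete CAT(0) space of dimension at most $n$, we have $\lambda(S) = 0$.
\end{proposition}
\begin{proof}
Let $A \subset S$ have $n+1$ elements. By (\ref{presentation}), each $T_{A,j}$ is conjugate to a set of words of length $\ell$ in $S$. So observation \ref{words} gives
$$ \lambda(T_{A,j}) \leq \ell \, \lambda(S) \qquad \text{for } 0 \leq j \leq n+1. $$
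The $T_{A,j}$ are the unions of $n+1$ of the $n+2$ sets $Y_{A,i}$. By corollary \ref{HellyDisplacement},
$$ \lambda(Y_{A,0} \cup \ldots \cup Y_{A,n+1}) \leq \ell \, \lambda(S). $$
By (\ref{factorisation}), every element of $B_N(A)$ is a product of $n+2$ elements of this union. With lemma \ref{growth}, we obtain
$$ \lambda(A) \ \leq \ \frac{2}{\sqrt{N}} \, \lambda(B_N(A)) \ \leq \ \frac{2(n+2)\ell}{\sqrt{N}} \, \lambda(S). $$
Corollary \ref{HellyDisplacement}, applied to the one-element subsets of $S$, shows that $\lambda(A) = \lambda(S)$ for some choice of $A$.
By notation \ref{parameters}, the factor $2(n+2)\ell/\sqrt{N}$ is smaller than 1. So $\lambda(S) = 0$.
\end{proof}

\begin{proof}[Proof of theorem {\rm \ref{main}}]
The group $G$ defined in (\ref{presentation}) is torsion-free and has a finite aspherical presentation complex. By lemma \ref{cubulated}, it is hyperbolic and cubulated, so $\dimss G$ is finite.
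Let $G$ act by semisimple isometries on $X$, with $\dim X \leq n$, and let $s \in S$. By proposition \ref{zero}, the infimum of $d(x,sx)$ is zero, so $s$ fixes a point. As $s$ has infinite order, the action is not proper. Hence $\dimss G > n$.
\end{proof}

\begin{rem}
We have not determined the exact CAT(0) dimension of the group (\ref{presentation}), so the case $g = 2$ of theorem \ref{pairs} is obtained only for an unbounded set of values of~$n$. Nor do we claim that our lower bounds are inherited by subgroups of finite index.
\end{rem}

\section{Appendix: The growth of the joint displacement}

For completeness, we give the circumcentre argument for lemma \ref{growth}. Breuillard and Fujiwara \cite{BreuillardFujiwara} credit its Hilbert space version to V.~Lafforgue.

Fix $x \in X$. For $k \geq 0$, put
$$ \rho_k(y) := \max_{g \in B_k(A)} d(y,gx)^2 . $$
This function attains its minimum $R_k$ at the circumcentre $c_k$ of the finite set $B_k(A)x$ \cite[II.2.7]{BH}, and $R_0 = 0$.
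Let $y_t$, $0 \leq t \leq 1$, be the geodesic from $c_k$ to a point $y$. The CAT(0) inequality gives
$$ R_k \leq \rho_k(y_t) \leq (1-t)R_k + t\rho_k(y) - t(1-t)\,d(y,c_k)^2 . $$
Subtracting $R_k$, dividing by $t$ and letting $t$ tend to zero, we get
$$ d(y,c_k)^2 \leq \rho_k(y) - R_k . $$

For $a \in A \cup \{1\}$, we have $a^{-1}B_k(A) \subset B_{k+1}(A)$, so $\rho_k(ac_{k+1}) \leq R_{k+1}$.
Thus $c_{k+1}$ and all its images under $A$ lie within distance $\sqrt{R_{k+1}-R_k}$ of $c_k$, and
$$ \lambda(A)^2 \leq 4(R_{k+1} - R_k). $$
Summing over $0 \leq k < N$ yields $N\lambda(A)^2 \leq 4R_N \leq 4\rho_N(x)$. Taking the infimum over $x \in X$ proves the lemma. \qed

\end{document}
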